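\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate,hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Blow-up sets of embedded minimal disks]{The sets on which curvatures of embedded minimal disks blow up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, locally, the curvature blow-up sets of sequences of properly embedded minimal disks in open subsets of $\RR^3$. Such a set lies locally in a curve whose tangent has modulus of continuity $t\log\log(1/t)$. This modulus is optimal, so the set need not lie in a $C^{1,1}$ curve. This answers questions of White.
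\end{abstract}

\maketitle

\section*{Introduction}

Consider minimal disks $D_n$ properly embedded in an open set $U\subset\RR^3$. A relatively closed set $K\subset U$ is their {\bf blow-up set} if each point of $K$ is a limit of points $p_n\in D_n$ at which the curvature tends to infinity, while the curvatures are uniformly bounded on compact subsets of $U\setminus K$. Every sequence has a subsequence that has a blow-up set $K$ and converges smoothly in $U\setminus K$ to a minimal lamination $L$. White~\cite{W} proved that $K$ lies locally in a $C^1$ curve. He asked whether that curve can be taken to be $C^{1,1}$, and whether all closed subsets of $C^{1,1}$ or of $C^1$ curves occur.

We determine exactly which sets occur locally. Put
\[
 \lambda(t)=\log\log(16+1/t).
\]

\begin{theorem}\label{Necessary}
Let $K$ be a blow-up set. Each point of $K$ has a neighborhood $W$ for which there are a unit vector field $\nu$ on $K\cap W$ and a constant $C$ such that
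\begin{align}
 |\nu(p)-\nu(q)|&\le C|p-q|,\label{Lip}\\
 |\nu(p)\times(q-p)|&\le C|p-q|^2\lambda(|p-q|)\label{Chord}
\end{align}
for all distinct $p,q\in K\cap W$.
\end{theorem}

\begin{theorem}\label{Sufficient}
Conversely, let $K$ be a closed subset of a compact embedded $C^1$ arc whose unit tangent $\nu$ satisfies \eqref{Lip} and \eqref{Chord} for all distinct $p,q\in K$. Then $K$ is the blow-up set of a sequence of minimal disks properly embedded in an open set homeomorphic to a ball.
\end{theorem}

\begin{corollary}\label{Answers}
\begin{enumerate}[\upshape(1)]
\item A closed set agrees with a blow-up set near one of its points if and only if, near that point, it carries a unit vector field satisfying \eqref{Lip} and \eqref{Chord}.
\item Locally and after a rotation, every blow-up set lies in the graph of a $C^1$ function $\phi:\RR\to\RR^2$ with
\[
 |\phi'(s)-\phi'(t)|\le C|s-t|\,\lambda(|s-t|).
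\]
In particular, $\phi$ is locally $C^{1,\alpha}$ for every $\alpha<1$.
\item There is a countable blow-up set for which $t\lambda(t)$ cannot be replaced by any modulus that is $o(t\lambda(t))$. It lies in no $C^{1,1}$ curve.
\item Every closed subset of a compact embedded $C^{1,1}$ arc is a blow-up set. Some countable closed subsets of $C^1$ arcs are not.
\end{enumerate}
\end{corollary}

Before White's theorem, the work of Colding and Minicozzi~\cite{CM4} placed $K$ in Lipschitz curves. Meeks~\cite{M1,M2} proved $C^{1,1}$ regularity when $K$ is itself a curve, so the factor $\lambda$ is due to the gaps in $K$. In the other direction, Meeks and Weber~\cite{MW} realized $C^{1,1}$ curves. Hoffman and White~\cite{HW1}, and then Kleene~\cite{K1}, realized all closed subsets of a line segment, following examples in \cite{CMex,D,Kh}. Kleene~\cite{K2} suggested that the line could be replaced by a smooth curve.

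Several ideas below come from earlier work. Following the curve of vertical tangent planes, and using the Harnack inequality to get \eqref{Lip}, go back to Meeks. The sublinear growth of the separation between sheets is due to Colding and Minicozzi \cite[Proposition II.2.12]{CM1}, as is the use of Cauchy integrals on multivalued graphs (\cite[Lemma 14.1]{CMexc}; see also \cite{BB}). Our examples are Bj\"orling surfaces, as in \cite{MW}. We prove that they are embedded by placing them in a family that foliates the complement of the axis, as the rotated disks of \cite{HW1,HW2} do when the axis is straight.

Two questions are left open:
\begin{enumerate}
\item Do Theorems~\ref{Necessary} and~\ref{Sufficient} hold in Riemannian $3$-manifolds?
\item Which sets occur globally when $U$ is prescribed, say as the unit ball?
\end{enumerate}

\section{Preliminaries}

We write points of $\RR^3=\CC\times\RR$ as $(\zeta,x_3)$. The {\bf curvature} of a surface is the norm $|A|$ of its second fundamental form. Let
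\[
 \nn(\sigma)=\frac{(2\sigma,\,1-|\sigma|^2)}{1+|\sigma|^2}.
\]
We use the Weierstrass representation in the following form. On an oriented minimal disk there are holomorphic functions $\xi,\eta,z$ with
\begin{equation}\label{Weier}
 \zeta=\xi-\bar\eta,\qquad x_3=2\re z,\qquad dz^2=d\xi\,d\eta .
\end{equation}
The length element is $|d\xi|+|d\eta|$. If $g=dz/d\xi$, then $d\eta=g^2d\xi$, and $\nn(1/g)$ is a unit normal. The tangent plane is vertical exactly where $|g|=1$. Where $|g|<1$, the function $\xi$ is a local coordinate, the surface is locally a graph with slope $2|g|/(1-|g|^2)$, and $g$ is a smooth function of the gradient. Reversing the orientation replaces $(\xi,\eta,z)$ by $(-\bar\eta,-\bar\xi,\bar z)$.

On a helicoid with vertical axis, $\log g$ is a global coordinate and
\begin{equation}\label{Helicoid}
 \xi=\xi_*\pm\frac{\rho}{2ig}
\end{equation}
for constants $\xi_*$ and $\rho>0$. We call $\rho$ the {\bf pitch}. On the axis, $|A|=\sqrt2/\rho$.

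In this section and the next, the disks $D_n$ have blow-up set $K$ and limit lamination $L$. By the convex hull property, they meet each ball in $U$ in a union of disks. We need the following known results.

\begin{theorem}\label{Known}
\begin{enumerate}[\upshape(1)]
\item Through each $p\in K$ passes a smooth minimal graph $L_p$ such that $L_p\setminus\{p\}$ lies in a leaf of $L$. The line $\VV(p)=(\Tan_pL_p)^\perp$ depends continuously on $p$.
\item Let $x_n\in D_n$ converge in $U$ and let $s_n\to0$. A subsequence of $(D_n-x_n)/s_n$ either converges smoothly to a union of parallel planes, or converges smoothly with multiplicity one to a helicoid, or has a line as its blow-up set and converges off that line to the foliation by perpendicular planes.
\item For each $\delta>0$ there is a $C$ with the following property. Let $\Sigma\ni0$ be a compact embedded minimal disk with boundary in the sphere $\{|x|=R\}$. Suppose $s<R$ and $|A|\ge C/s$ at a point of $\Sigma\cap\{|x|<s\}$. Then, after a rotation, $\Sigma\cap\{|x_3|\le\delta|\zeta|\}$ contains a $2$-valued graph over $\{2s\le|\zeta|\le R/C\}$ with gradient at most $\delta$.
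\end{enumerate}
\end{theorem}

(For (1), see \cite[Theorem 5.8]{CM2} and \cite[Theorem 4]{W}. Assertion (3) is \cite[Theorem 0.2]{CM2}. When the curvatures blow up, (2) follows from \cite[Theorem 0.1]{CM4} and \cite{M1}; see \cite[Theorem 5]{W}. Otherwise, a nonflat leaf of the limit has unstable universal cover, so it has multiplicity one and is simply connected. It is proper by \cite{CY} and a helicoid by \cite{MR}, and no plane or second helicoid is disjoint from it. See also \cite[\S1]{HW2}.)

Since $D_n\to L$ smoothly off $K$,
\begin{equation}\label{NoCross}
 \text{no smooth limit of pieces of the $D_n$ meets $L_p\setminus\{p\}$ transversally.}
\end{equation}

\begin{lemma}\label{BlowUp}
Suppose $a_n\in D_n$ converges to $p\in K$, and the tangent planes at the $a_n$ contain lines converging to $\VV(p)$. Let $\rho_n=\sqrt2/|A(a_n)|$. Then $\rho_n\to0$, and a subsequence of $(D_n-a_n)/\rho_n$ converges with multiplicity one to a helicoid with axis $\VV(p)$. If $r_n\to0$ and $r_n/\rho_n\to\infty$, then $(D_n-a_n)/r_n$ converges smoothly off $\VV(p)$ to the foliation by planes perpendicular to $\VV(p)$.
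\end{lemma}

\begin{proof}
Take $\VV(p)$ to be vertical. Let $s_n$ be the largest number such that $|A|\le1/s_n$ at all points of $D_n$ within distance $s_n$ of $a_n$. Then $s_n\to0$, and equality holds at some point $x_n$ with $|x_n-a_n|\le s_n$. For each $\delta>0$, Theorem~\ref{Known}(3) gives $2$-valued graphs in $D_n$ with gradient at most $\delta$ over annuli centered at $x_n$. The annuli have inner radius $O(s_n)$ and fixed outer radius. By \eqref{NoCross}, any limit of their planes is within angle $10\delta$ of horizontal.

Apply Theorem~\ref{Known}(2) to $(D_n-a_n)/s_n$. The points $x_n$ exclude the first alternative. Since $\delta$ is arbitrary, the $2$-valued graphs show that a limit helicoid has vertical axis and that a limit foliation is horizontal. The curvatures are bounded in the unit ball, and the limiting tangent plane at the origin is vertical. Hence the limit is a helicoid, the origin is on its axis, and $\rho_n$ is comparable to $s_n$.

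The curvatures of $(D_n-a_n)/r_n$ blow up at the origin, so the third alternative holds for them. The same $2$-valued graphs show that the foliation is horizontal.
\end{proof}

\section{Regularity}

In this section $\eps=1/100$, and $K_0$ is a compact subset of $K$. Given distinct $p,q\in K_0$, we put
\[
 d=|p-q|,\qquad m=\lceil\log(1/d)\rceil,
\]
and we use coordinates in which $p=0$ and $\VV(p)$ is vertical. An {\bf axis point} is a point $a\in D_n$ with vertical tangent plane. For such a point let $\rho(a)=\sqrt2/|A(a)|$. The {\bf jump} of a function $F$ of polar coordinates is
\[
 [F](r,\theta)=F(r,\theta+2\pi)-F(r,\theta).
\]

\begin{lemma}\label{Spiral}
After a dilation of $\RR^3$, there are constants $R$ and $d_0$ such that the following holds whenever $d<d_0$ and $n$ is large. There is a curve $\gamma\subset D_n$ of axis points, containing points $p_n\to p$ and $q_n\to q$. Give $D_n$ either orientation, and normalize $\xi(p_n)=0$. Then $\gamma$ contains consecutive solutions $a_k$ of $g=1$, where $-m\le k\le N+m$ and $N=N(n)$, such that, with $\rho_k=\rho(a_k)$ and $c_k=\xi(a_k)$:
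\begin{enumerate}[\upshape(1)]
\item The points $a_0,a_N$ are, in some order, within distance $o(1)$ along $\gamma$ of $p_n,q_n$. The arc from $a_k$ to $a_{k+1}$ has length at most $7\rho_k$, and $\sum\rho_k\le d$. If $|k|\le m$ or $|k-N|\le m$, then $\rho_k\to0$ as $n\to\infty$.
\item The segment from $c_k$ to $1$ lifts under $\xi$ to a path $\ell_k$ starting at $a_k$, along which $|g|\le2$. The inverse of $\xi$ along $\ell_k$ continues to a map $X_k$ from the multivalued annulus
\[
 S_k=\{\xi=c_k+re^{i\theta}: R\rho_k\le r\le10,\ |\theta|\le6\pi\}
\]
to $D_n$, with $\theta$ near $0$ on $\ell_k$. On $S_k$,
\[
 |g|\le\eps,\qquad |X_k-a_k-(\xi-c_k,0)|\le\eps r .
\]
Continuing $X_k$ through one counterclockwise turn gives $X_{k+1}$.
\item $|[g]|\le\eps\,|[X_k]|/r$ wherever the jumps are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{BlowUp} and the continuity of $\VV$ give the following, by contradiction. For each $\delta>0$ and each sufficiently large $R$, there is an $r_0>0$ such that for large $n$, for all $p\in K_0$, and for all axis points $a$ with $|a|<r_0$:
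\begin{enumerate}[(a)]
\item In the ball of radius $10R$, the surface $(D_n-a)/\rho(a)$ is a single sheet $C^2$-close to a helicoid of pitch $1$ about the $x_3$-axis. It is as close as we like if $r_0$ is small and $n$ is large.
\item $D_n$ has slope at most $\delta$ at its points $a+(\zeta,x_3)$ with $R\rho(a)/2\le|\zeta|\le20r_0$ and $|x_3|\le|\zeta|$.
\end{enumerate}
We dilate so that $r_0=1$.

By (a), the axis points in the unit ball form nearly vertical curves along which $\arg g$ is strictly monotone. Consecutive solutions of $g=1$ are between $6\rho$ and $7\rho$ apart, and their values of $\rho$ differ by a factor less than $2$. By (a) and (b), no two axis points in the unit ball have the same height.

There are axis points $q_n\to q$. Otherwise, along a subsequence, the components of $D_n$ in some ball about $q$ would have Gauss images in hemispheres, and hence bounded curvature near $q$ by Osserman's estimate~\cite{O}. Since $q\in K$, (a) forces $\rho(q_n)\to0$. The same applies to $p$. The curve $\gamma$ through $p_n$ reaches the height of $q_n$, so it passes through $q_n$. This proves (1).

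On the helicoid \eqref{Helicoid}, $\xi$ is the universal covering of $\CC\setminus\{\xi_*\}$. The solutions of $g=1$ form the fiber over one of the points $\xi_*\pm i\rho/2$, and consecutive solutions differ by one turn. Along a ray from that point in nearly the positive real direction, $|g|<3/2$. Note that $|c_k|\le8d$. So by (a), if $R$ is large and the $a_k$ are numbered in the appropriate direction, (2) holds for $r\le3R\rho_k$, even with $\eps/2$ in place of $\eps$.

Now extend $X_k$ by lifting rays. While a lift stays in the region in (b), we have $|g|\le\delta$, and so $|\partial_r(X_k-(\xi,0))|\le3\delta$. For small $\delta$, this keeps the lift in that region and gives the inequalities in (2). The relation between $X_k$ and $X_{k+1}$ persists by uniqueness of lifts.

The same argument works with any number of turns and any $\eps$, after increasing $R$ and decreasing $r_0$. Suppose (3) failed for $R$ arbitrarily large and $r_0$ arbitrarily small. Translating the counterexamples by $-a_k$ and dilating by $1/r$, we would get multivalued minimal graphs $u$, over domains exhausting the universal cover of $\CC\setminus\{0\}$, with $\nabla u\to0$ and hence $\nabla^2u\to0$. The separation $[u]$ has no zeros, because $D_n$ is embedded and consecutive sheets are distinct near the axis. It solves a linear elliptic equation that converges to Laplace's equation. Positive harmonic functions on the cover are constant, so the Harnack inequality gives $\nabla[u]/[u]\to0$ locally uniformly. Thus the gradients at the two points compared in (3) differ by $o(1)$ times the distance between those points, a contradiction.
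\end{proof}

\begin{proof}[Proof of Theorem~\ref{Necessary}]
Let $K_0$ be a compact neighborhood in $K$ of the given point, and use the notation of Lemma~\ref{Spiral}. We take $d$ small and then $n$ large, passing to subsequences as needed. Constants $C$ do not depend on $p,q,k,n$. We will show that the angle between $\VV(p)$ and $\VV(q)$ is at most $Cd$, and that
\begin{equation}\label{Goal}
 |\eta(a_N)-\eta(a_0)|\le Cd^2\lambda(d)+o(1).
\end{equation}
Then $|\eta(q_n)-\eta(p_n)|$ satisfies the same bound. By reversing the orientation, so does $|\xi(q_n)-\xi(p_n)|$. Hence $|\zeta(q)|\le Cd^2\lambda(d)$ by \eqref{Weier}. The theorem follows, with $\nu$ a continuous choice of unit vector in $\VV$.

\medskip\noindent{\bf Step 1: a single turn.}
By \eqref{Weier} and Lemma~\ref{Spiral}(3),
\[
 |d[X_k]|\le3|[g]|\,|d\xi|\le\frac{|[X_k]|}{4r}\,|d\xi| .
\]
Also $|[X_k]|\le C\rho_k$ at $r=R\rho_k$. Integrating outward gives
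\begin{equation}\label{Outward}
 |[X_k]|\le C\rho_k^{3/4}r^{1/4},\qquad |[g]|\le C(\rho_k/r)^{3/4}.
\end{equation}
Let $P_k$ be the value of $|[X_k]|$ at the endpoint $\xi=1$ of $\ell_k$. Integrating from there gives, in $S_k$,
\begin{equation}\label{Inward}
 |[g]|\le2\eps P_kr^{-5/4}\ \text{ along }\ell_k,\qquad |[g]|\le CP_k\ \text{ where }|\xi|=1 .
\end{equation}

Let $O_k$ be the lift of the unit circle that runs from the end of $\ell_k$ to the end of $\ell_{k+1}$. For $|\xi_0|<1$ put
\[
 \varphi_k(\xi_0)=\frac1{2\pi i}\int_{O_k}\frac{g\,d\xi}{\xi-\xi_0},\qquad h(\xi_0)=\log\frac2{1-|\xi_0|}.
\]
By \eqref{Inward},
\begin{equation}\label{Difference}
 |\varphi_k-\varphi_{k-1}|\le CP_kh .
\end{equation}
We claim that
\begin{equation}\label{Cauchy}
 |g-\varphi_k|\le C\min(1,\rho_k/r)^{3/4}\,h\quad\text{along }\ell_k .
\end{equation}
This is clear for $r\le4R\rho_k$. At a point $\xi_0$ with larger $r$, apply Cauchy's formula to $g$ on the region between the circle $|\xi-c_k|=R\rho_k$ and the unit circle. Cut the region along the segment from $c_k$ to $1$, with a semicircular detour of radius $\frac12\min(r,1-|\xi_0|)$ on the clockwise side of $\xi_0$. The unit circle contributes $\varphi_k(\xi_0)$, and the inner circle contributes $O(\rho_k/r)$. The two sides of the cut contribute at most $\int|[g]|\,|d\xi|/|\xi-\xi_0|$. By \eqref{Outward}, this is at most $C(\rho_k/r)^{3/4}h(\xi_0)$.

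\medskip\noindent{\bf Step 2: the leaves through $p$ and $q$.}
Consider the indices $k$ within $m$ of whichever of $0,N$ corresponds to $p$. For these, $\rho_k\to0$ and $c_k\to0$. By \eqref{Outward}, the maps $X_k$ converge to a common single-valued map on $\{0<|\xi|<10\}$. It extends across $0$ to a conformal minimal immersion $X^0$ with $X^0(0)=p$, whose function $g=g_0$ satisfies $|g_0|\le\eps$. The image is the graph of a function $u_p$. By \eqref{NoCross}, it is tangent to $L_p$ at $p$. Thus $g_0(0)=0$, and $|g_0|\le\eps|\xi|$ by the Schwarz lemma. In the same way, the other end gives a graph $u_q$ through $q$ that is normal to $\VV(q)$.

For a large constant $C_1$, the $X_k$ fit together into a map $X$ on the strip
\[
 \{\xi=te^{i\theta}: C_1d\le t\le9,\ -2\pi m\le\theta\le2\pi(N+m)\}.
\]
On it, $|\zeta-\xi|\le2\eps|\xi|$ and $|d\zeta-d\xi|\le\eps^2|d\xi|$. So, after discarding one turn at each end, the image contains a multivalued graph $u$ over $\{2C_1d\le|\zeta|\le8\}$. By embeddedness, its separation $[u]$ has constant sign. Hence every turn lies between the first and the last, and those converge to $u_p$ and $u_q$.

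It follows that $u_q-u_p$ does not change sign on the annulus, nor, by the maximum principle, on the disk $\{|\zeta|\le8\}$. Its absolute value at $\zeta(q)$ is at most $2d$. By the Harnack inequality and interior estimates, $u_q-u_p$ and its gradient are $O(d)$ on $\{|\zeta|\le7\}$. This bounds the angle between $\VV(p)$ and $\VV(q)$ by $Cd$.

It also gives $|u-u_p|\le Cd$ for $|\zeta|\le7$. By interior estimates,
\begin{equation}\label{Trapped}
 |u-u_p|+|\zeta|\,|\nabla u-\nabla u_p|\le Cd\qquad(3C_1d\le|\zeta|\le6),
\end{equation}
away from the first and last turns. Finally, let $w_k$ be the value of $|[u]|$ at the point with polar coordinates $(1,2\pi k)$. The sum of the $w_k$ telescopes, so
\begin{equation}\label{Sum}
 \sum_{k=0}^Nw_k\le Cd .
\end{equation}

\medskip\noindent{\bf Step 3: the double logarithm.}
Consider the smaller strip
\[
 4C_1d\le t\le5,\qquad -2\pi(m-3)\le\theta\le2\pi(N+m-3).
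\]
Along one of its rays, let $y(t)$ be the horizontal distance between $X(\xi)$ and $X^0(\xi)$. Then $y(4C_1d)\le Cd$. By \eqref{Trapped},
\[
 |g-g_0|\le C(d/t+y),\qquad |g|+|g_0|\le C(t+d/t).
\]
Therefore
\[
 y'\le|g^2-g_0^2|\le C(d+d^2/t^2+y),
\]
and Gronwall's inequality gives $y\le Cd$. With \eqref{Trapped}, this shows that $|X-X^0|\le Cd$ on the smaller strip.

The third component of $X-X^0$ is a harmonic function of $\log\xi$, and its gradient has length $2t|g-g_0|$. For $-\pi\le\theta\le2\pi N+3\pi$, the ends of the strip are farther away than its sides, by the choice of $m$. So the gradient estimate for bounded harmonic functions gives
\begin{equation}\label{Bloch}
 |g-g_0|\le\frac{Cd}{t}\left(\frac1{\log(t/(4C_1d))}+\frac1{\log(5/t)}\right).
\end{equation}
Let $0\le k\le N$. By \eqref{Bloch}, $|g-g_0|\le Cd$ on $O_k$, and hence
\begin{equation}\label{Close}
 |\varphi_k-g_0|\le Cd\,h .
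\end{equation}
The part of $\ell_k$ with $|\xi|\le8C_1d$ has length $O(d)$, and $g$ is bounded there. On the rest, $|d\xi|\le C\,dt$, and the right side of \eqref{Bloch} has integral $O(d\lambda(d))$. Near $\xi=1$ it is $O(d)$, and powers of $h$ are integrable. Combining this with \eqref{Close} and \eqref{Cauchy}, we get
\begin{equation}\label{Radial}
 \int_{\ell_k}|g-\varphi_k|\,h\,|d\xi|\le C\min\bigl(d\lambda(d),\rho_k^{3/4}\bigr).
\end{equation}

\medskip\noindent{\bf Step 4: the size of $P_k$.}
Along $\ell_k$,
\[
 |g|\le2\eps r+Cd+C(\rho_k/r)^{3/4}.
\]
For $r\ge1/2$ this holds because $|g|\le\eps$. For $r\le1/2$ it follows from \eqref{Cauchy}, \eqref{Close} and $|g_0|\le\eps|\xi|$.

The horizontal part of $[X_k]$ is $-\overline{[\eta]}$, and $|d[\eta]|\le|[g]|\,(2|g|+|[g]|)\,|d\xi|$. Integrate along $\ell_k$ from $r=R\rho_k$. Use \eqref{Inward} against the term $2\eps r$, and \eqref{Outward} against all other terms. At $\xi=1$ this gives
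\[
 |[\eta]|\le\tfrac14P_k+C\rho_k+Cd\rho_k^{3/4}.
\]
On the other hand, $P_k\le2|[\eta]|+Cw_k$, by the bound $|\nabla u|\le3\eps$ and the Harnack inequality for $[u]$. Hence
\begin{equation}\label{Period}
 P_k\le C\bigl(w_k+\rho_k+d\rho_k^{3/4}\bigr).
\end{equation}
Together with \eqref{Outward}, this also shows that $P_k\le C\min(d,\rho_k^{3/4})$.

\medskip\noindent{\bf Step 5: summation.}
The form
\[
 \omega_k=(g-\varphi_k(\xi))^2d\xi=d\eta-2\varphi_k(\xi)\,dz+\varphi_k(\xi)^2d\xi
\]
is holomorphic on the subset $\{|\xi|<1\}$ of $D_n$. The components of that subset are simply connected, by the maximum principle.

Regard $g|_{O_k}$ as an $L^2$ function on the unit circle. The boundary value of $\varphi_k$ is its part with nonnegative Fourier modes. So $(g-\varphi_k)^2$ has only modes of order at most $-2$, and $\int_{O_k}\omega_k=0$. Apply Cauchy's theorem to the loop formed by $\ell_k$, $O_k$, $\ell_{k+1}$ and an arc of $\gamma$. (Use circles of radius less than $1$ and pass to the limit. This is legitimate because $\varphi_k$ converges in $L^2$ to its boundary value and $|\varphi_k|\le Ch$.) We get
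\[
 \int_{a_k}^{a_{k+1}}\omega_k=\int_{\ell_k}\omega_k-\int_{\ell_{k+1}}\omega_k .
\]
On $\gamma$ we have $|g|=1$, and $|\varphi_k|\le Cd$ by \eqref{Close}. So the left side is $\eta(a_{k+1})-\eta(a_k)+O(d\rho_k)$. Summing,
\[
 \eta(a_N)-\eta(a_0)=O(d^2)+\int_{\ell_0}\omega_0-\int_{\ell_N}\omega_N+\sum_{k=1}^N\int_{\ell_k}(\omega_k-\omega_{k-1}).
\]
By \eqref{Cauchy}, the first two integrals are $O(\rho_0+\rho_N)=o(1)$. By \eqref{Difference},
\[
 |\omega_k-\omega_{k-1}|\le CP_kh\,\bigl(|g-\varphi_k|+P_kh\bigr)|d\xi| .
\]
So by \eqref{Radial}, \eqref{Period} and \eqref{Sum}, the last sum is at most
\[
 C\sum P_k\min\bigl(d\lambda(d),\rho_k^{3/4}\bigr)
 \le Cd\lambda(d)\sum(w_k+\rho_k)+Cd\sum\rho_k^{3/2}\le Cd^2\lambda(d).
\]
This proves \eqref{Goal}.
\end{proof}

\section{Existence}

Fix $M>1$. In this section $\eps$ is small depending on $M$, and, until the proof of Theorem~\ref{Sufficient}, constants $C$ depend only on $M$. We write $w=x+iy$.

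An {\bf $\eps$-block} consists of a region $Z=\{|y|\le Y(x)\}$, with $Y$ positive and continuous, and holomorphic functions $f,\sigma$ near $Z$ that satisfy the following conditions, where $r=|f|e^y$:
\begin{enumerate}[({B}1)]
\item On $\RR$, $f$ is real, $f\le\eps^2$, $\sup|\sigma|<M$, and $f$ and $\sigma'$ are integrable.
\item On $Z$, $\re f>0$ and $|f'|\le\eps\re f$. On $\partial Z$, $e^{|y|}\re f\ge1$.
\item On $Z$, $|\sigma'|\le\eps\max(1,r^{-1/4})\re f$.
\item As $|x|\to\infty$ in $Z$, $f\to0$ uniformly, and eventually $|\sigma'|\le\eps\re f$.
\end{enumerate}
The {\bf axis} of the block is the curve $c:\RR\to\RR^3$, determined up to translation, with
\[
 c'=f\,(2\sigma,\,1-|\sigma|^2).
\]
It has finite length and unit tangent $\nn(\sigma)$. It will be the axis of a bent helicoid with pitch comparable to $f$.

Call a compact embedded $C^1$ arc $\Gamma$ of length at least $10$ {\bf $\eps$-straight} if it meets each ball of radius $1/\eps$ centered on it in a single arc, along which the unit tangent varies by less than $\eps$. Let $\Gamma'$ be $\Gamma$ with a piece of length $3$ removed from each end. Mollifying the arclength parametrization at scale $1$ turns $\Gamma'$ into a smooth arc $\Gamma_0$ that is $C\eps$-close to $\Gamma'$ and has curvature at most $C\eps$. The {\bf tube} of $\Gamma$ is
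\[
 U=\{\dist(\cdot,\Gamma_0)<1/4\}.
\]
It contains $\Gamma'$ and is homeomorphic to a ball.

\begin{proposition}\label{Disk}
Let $\Gamma$ be $\eps$-straight. Suppose that, after reparametrization, the position and unit tangent of the axis $c$ of an $\eps$-block are within $\eps$ of those of $\Gamma$. If $\eps$ is small, there is a minimal disk $D$, properly embedded in the tube of $\Gamma$, such that:
\begin{enumerate}[\upshape(1)]
\item $D$ contains the part of the axis corresponding to $\Gamma'$, and $|A(c(x))|\ge1/(Cf(x))$ there.
\item For each $a\in D$ there is an $x$ with $|A(a)|\le C/(f(x)+|a-c(x)|)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (B2), $\log|f|$ and $\log\re f$ have gradients of length at most $\eps$. So $r$ increases with $y$, and
\[
 \Omega=\{w\in Z:|f|e^{|y|}\le1\}
\]
has the form $\{|y|\le Y_0(x)\}$, with $r=1$ on its upper edge. On $\Omega$,
\begin{equation}\label{Small}
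 |f|\le\min(\eps^2e^{\eps|y|},e^{-|y|})\le\eps e^{-|y|/4},\qquad |\sigma'|\le\eps e^{-|y|/2}.
\end{equation}
In particular $|\sigma(w)-\sigma(x)|\le2\eps$.

Let $\sigma^*(w)=\overline{\sigma(\bar w)}$. For real $\beta$, let $E=e^{i(w+\beta)}$ and
\[
 s_1=\sigma+E,\qquad s_2=1-\sigma^*E,\qquad
 (d\xi,d\eta,dz)=\frac{f}{2E}\,(s_1^2,\,s_2^2,\,s_1s_2)\,dw .
\]
By \eqref{Weier}, these data define a conformal harmonic map $X_\beta:\Omega\to\RR^3$. Its derivative along $\RR$ is $c'$, so we may take $X_\beta=c$ on $\RR$.

Let $T(\sigma,a)=(\sigma^2a-\bar a,\,2\re(\sigma a))$. This vector is perpendicular to $\nn(\sigma)$ and has length $(1+|\sigma|^2)|a|$. Integrate vertically from $\RR$. The terms containing $E^{-1}$ and $E$ give, respectively, the upper and lower halves of the integral in
\begin{equation}\label{Family}
 F(x,y,\theta):=X_{\theta-x}(w)=\tilde c(w)+\int_{-y}^yT\Bigl(\sigma(x+is),\tfrac i2e^{s-i\theta}f(x+is)\Bigr)ds .
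\end{equation}
Here $\tilde c$ is the real part of the holomorphic extension of $c$ to $\CC^3$. It is even in $y$, and
\[
 \tilde c_x=\bigl(f\sigma+\overline{f\sigma^*},\ \re(f(1-\sigma\sigma^*))\bigr).
\]
By \eqref{Family}, $X_\beta(\bar w)=X_{\beta+\pi}(w)$, so it suffices to make estimates for $y\ge0$.

We have $|\sigma^*-\bar\sigma|\le4\eps$, and hence
\[
 |s_1|^2+|s_2|^2=(1+|\sigma|^2)(1+|E|^2)+O(\eps).
\]
So $X_\beta$ is an immersion with conformal factor comparable to $r$. Its normal $\nu=\nn(s_1/s_2)$ is a Lipschitz function of $(s_1,s_2)$. By \eqref{Small}, the $w$-derivative of $\nu$ is bounded above, and it is bounded below on $\RR$. Since $r\ge f(x)$ and $|X_\beta(w)-c(x)|\le Cr$, the curvature bounds in (1) and (2) follow. It remains to find an embedded disk.

The integral in \eqref{Family} is odd in $y$ and real-linear in $e^{-i\theta}$. So $F$ is a smooth function of $(x,v)$, where $v=ye^{-i\theta}$, on the solid cylinder
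\[
 \mathcal C=\{(x,v)\in\RR\times\CC:|v|<Y_0(x)\}.
\]
We claim that $F$ is a local diffeomorphism. At $v=0$, the differential $c'\,dx+T(\sigma,if\,dv)$ is invertible. For $y>0$, the vectors $F_y$ and $F_x+F_\theta$ span the tangent plane of $X_{\theta-x}$. Thus it suffices to show that $\nu\cdot F_x>0$.

Fix $w$. Write $r=r(w)$, $\phi=\re f(w)$, $\nu=\nu(w)$, and $w_t=w-it$ for $0\le t\le2y$. By (B2) and (B3),
\begin{equation}\label{Vertical}
 |f(w_t)|\le e^{\eps t}re^{-y},\qquad |f'(w_t)|\le\eps e^{\eps t}\phi,\qquad |\sigma'(w_t)|\le\eps e^{t/3}\phi/r .
\end{equation}
Since $|\nu-\nn(\sigma(w))|\le Ce^{-y}$ and $\phi/r\le e^{-y}$, it follows that
\[
 |\nu-\nn(\sigma(w_t))|\le Ce^{-y}(1+te^{t/3}).
\]
Differentiate the integrand in \eqref{Family} with respect to $x$. At $s=y-t$, the $\nu$-component of the result has absolute value at most
\[
 Ce^{y-t}\Bigl(|f'(w_t)|\,|\nu-\nn(\sigma(w_t))|+|f(w_t)|\,|\sigma'(w_t)|\Bigr)\le C\eps\phi e^{-t/2}.
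\]
So the integral contributes at most $C\eps\phi\min(1,y)$ in absolute value to $\nu\cdot F_x$.

In $\nu\cdot\tilde c_x$, replace $\sigma^*(w)$ by $\overline{\sigma(w)}$ in both factors. By \eqref{Vertical}, the error is at most
\[
 C|f(w)|\,|\sigma(w)-\sigma(\bar w)|\le C\eps\phi\,ye^{-y/3}.
\]
After the replacement, $\tilde c_x$ becomes $\phi(1+|\sigma|^2)\nn(\sigma)$. Also $s_1/s_2$ becomes $(\sigma+E)/(1-\bar\sigma E)$, which is the image of $E$ under a rotation of the sphere taking $0$ to $\sigma$. Since $\nn(E)\cdot\nn(0)=\tanh y$, we conclude that
\[
 \nu\cdot F_x\ge\phi\,\bigl(\tanh y-C\eps\min(1,y)\bigr)>0 .
\]
This proves the claim.

By \eqref{Small}, \eqref{Family} and the bound $|f(w_t)-f(w)|\le(e^{\eps t}-1)|f(w)|$,
\[
 F=c(x)+T\bigl(\sigma(x),ie^{-i\theta}f(w)\sinh y\bigr)+O(\eps).
\]
The second term is bounded and perpendicular to $c'(x)$. Where $r=1$, its length is at least $\frac12-\eps$. Hence $F$ maps the side of $\mathcal C$, and all points with $|x|$ large, outside the closure of the tube $U$. Thus $F:F^{-1}(U)\to U$ is a proper local diffeomorphism, and so a covering. Since $U$ is simply connected, $F$ is injective on each component of $F^{-1}(U)$.

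Now $X_0$ is the composition of $F$ with the proper embedding $w\mapsto(x,ye^{-ix})$ of the interior of $\Omega$ in $\mathcal C$. So $X_0$ properly embeds each component of $X_0^{-1}(U)$ in $U$. Let $D$ be the image of the component containing the part of the axis in (1).

The whole surface $X_0(\Omega)$ lies within distance $C$ of $\Gamma_0$. There $\dist^2(\cdot,\Gamma_0)$ is $C^{1,1}$ and piecewise smooth. Its Hessian has two eigenvalues equal to $2$ and a third that is at least $-C\eps$. It is therefore subharmonic on the surface. By the maximum principle, the components of $X_0^{-1}(U)$ are simply connected, so $D$ is a disk.
\end{proof}

The next lemma produces the double logarithm.

\begin{lemma}\label{Short}
Given $\eps$, there is a $\delta>0$ with the following property. Suppose $0<d\le\delta$, and $\sigma_0,\sigma_1,s\in\CC$ satisfy
\[
 |\sigma_0|\le M-1,\qquad|\sigma_1-\sigma_0|\le\delta d,\qquad|s-\sigma_0|\le\delta d\lambda(d).
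\]
Then there is an $\eps$-block with $\sigma(-\infty)=\sigma_0$, $\sigma(\infty)=\sigma_1$ and $c(\infty)-c(-\infty)=d\,\nn(s)$, such that $|\sigma-\sigma_0|\le\delta\sqrt d$ on $\RR$. In particular, its axis has length at most $2d$.
\end{lemma}

\begin{proof}
Let $B=\log(1/d)$, $b=\sqrt B$ and $\Lambda=B+2b$. These are large when $\delta$ is small. Put
\[
 Z=\{|y|\le B+3\log(B+|x|)\},
\]
\[
 P(w)=\frac{\Lambda}{\pi(\Lambda^2+w^2)}=\frac1{2\pi}\Bigl(\frac1{\Lambda+iw}+\frac1{\Lambda-iw}\Bigr).
\]
Then $\int_\RR P=1$. On $Z$ we have $|P|\le1/2$ and
\begin{equation}\label{Poisson}
 |P'|\le\frac Cb\re P,\qquad \frac b{b^2+|w-i\Lambda|^2}+\frac B{B^2+x^2}\le C\re P .
\end{equation}
Indeed, if $|x|\le10B$, then $|y|\le\Lambda-b$, and these bounds follow from
\[
 2\pi\re P=\frac{\Lambda-y}{|w-i\Lambda|^2}+\frac{\Lambda+y}{|w+i\Lambda|^2}.
\]
If $|x|\ge10B$, then $|y|$ and $\Lambda$ are at most $|x|/5$. In that case $\re P$ and $|P|$ are comparable to $B/x^2$, and $|P'|\le CB/|x|^3$.

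Let $J(w)=\frac3{2\pi}(\sin w/w)^4$, so that $\int_\RR J=1$. For $a\in\{b,B\}$, define the entire function
\[
 H_a(w)=\frac12+\int_0^{(w-i\Lambda)/a}J .
\]
It tends to $0$ and $1$ as $w\to-\infty$ and $w\to+\infty$ in $\RR$. We have $|J(w)|\le Ce^{4|\im w|}(1+|w|^2)^{-2}$, so by \eqref{Poisson},
\[
 |H_a'|\le C\,\frac{a^2}{a^2+x^2}\,e^{4|y-\Lambda|/a}\re P\quad\text{on }Z.
\]
On $Z$ we also have $|y-\Lambda|\le(B-y)_++2b+3\log(B+|x|)$ and $(B+|x|)^{12/a}\le C(1+|x|/a)$. Hence
\begin{equation}\label{Kernel}
 |H_a'|\le C\,\frac{e^{4(B-y)_+/b}}{1+|x|/B}\,\re P\quad\text{on }Z .
\end{equation}

Next we compute $\mu_a=\int_\RR PH_a$. The Fourier transform $\hat J$ is even, Lipschitz and supported in $[-4,4]$, with $\hat J(0)=1$. Moreover
\[
 H_a(x)=\frac12+\frac1\pi\int_0^{4/a}\hat J(at)\,\frac{\sin(t(x-i\Lambda))}t\,dt .
\]
Since $\int_\RR P(x)e^{\pm itx}dx=e^{-\Lambda t}$ for $t>0$,
\[
 \mu_a=\frac12+\frac1{2\pi i}\int_0^{4/a}\hat J(at)\,\frac{1-e^{-2\Lambda t}}t\,dt=\frac{\log(\Lambda/a)}{2\pi i}+O(1).
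\]
Thus
\begin{equation}\label{Gain}
 |\mu_B|\le C,\qquad|\mu_b-\mu_B|\ge\lambda(d)/C .
\end{equation}

Let $0\le t\le\delta d$. By \eqref{Gain}, there are unique $\alpha_b,\alpha_B\in\CC$ for which
\[
 \sigma=\sigma_0+d\,(\alpha_bH_b+\alpha_BH_B)
\]
satisfies $\sigma(\infty)=\sigma_1$ and $\int_\RR P\sigma=(1-t)s$. They depend continuously on $t$, and $|\alpha_b|+|\alpha_B|\le C\delta$. By \eqref{Kernel},
\[
 \int_\RR|\sigma'|\le C\delta de^{4b}\le\delta\sqrt d .
\]
So the variance $V(t)=\int_\RR P\,|\sigma-(1-t)s|^2$ is at most $\delta^2d$. By the intermediate value theorem, we can choose $t$ so that $V(t)=t+t(1-t)|s|^2$. For that $t$,
\[
 \int_\RR P\,(2\sigma,1-|\sigma|^2)=(1-t)\,(2s,1-|s|^2).
\]
Put
\[
 f=\frac{d}{(1-t)(1+|s|^2)}\,P .
\]
Then $c(\infty)-c(-\infty)=d\,\nn(s)$.

Condition (B1) is clear. Condition (B2) follows from \eqref{Poisson}, which gives $e^{|y|}\re f\ge B^2/C$ on $\partial Z$. Since $|f|\le d$, we have $r\le e^{y-B}$, and so $e^{4(B-y)_+/b}\le\max(1,r^{-1/4})$. Thus \eqref{Kernel} gives (B3) when $C\delta\le\eps$. It also gives (B4), because the fraction in \eqref{Kernel} tends to $0$ as $|x|\to\infty$ in $Z$.
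\end{proof}

\begin{lemma}\label{Long}
A compact regular real-analytic arc with curvature at most $\eps/C$, whose unit tangents lie in $\nn(\{|\sigma|\le M-1\})$, is the closure of the axis of an $\eps$-block.
\end{lemma}

\begin{proof}
Parametrize the arc analytically on an interval $[0,l]$ so that its velocity is $(2S,1-|S|^2)$. Then $|S'|\le\eps/2$ in a complex neighborhood of $[0,l]$. For large $\Lambda$, put
\[
 Z=\{|y|\le3\log(\Lambda+|x|)\},\qquad G(w)=\frac l2+\frac l\pi\arctan\frac w\Lambda,
\]
and let $f=G'$ and $\sigma=S\circ G$. As $\Lambda\to\infty$, the set $G(Z)$ shrinks to $[0,l]$, and $f$, $\arg f$ and $f'/f$ tend to $0$ uniformly on $Z$. Also $e^{|y|}\re f\ge l\Lambda^2/C$ on $\partial Z$. Since $|\sigma'|\le\eps|f|/2$, conditions (B1)--(B4) hold.
\end{proof}

\begin{lemma}\label{Join}
Let $(Z_j,f_j,\sigma_j)$, $1\le j\le N$, be $\eps$-blocks whose axes $c_j$ satisfy $c_j(\infty)=c_{j+1}(-\infty)$ and $\sigma_j(\infty)=\sigma_{j+1}(-\infty)$. For large $\tau$, the formulas
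\[
 f(w)=\sum_jf_j(w-j\tau),\qquad\sigma(w)=\sigma_1(-\infty)+\sum_j\bigl(\sigma_j(w-j\tau)-\sigma_j(-\infty)\bigr)
\]
define a $2\eps$-block on $Z=\bigcap_j(Z_j+j\tau)$. Let its axis $c$ start at $c_1(-\infty)$, and cut $\RR$ at the points $(j+\frac12)\tau$, $1\le j<N$, into intervals $I_1,\dots,I_N$. As $\tau\to\infty$, the difference between $(f,\sigma,c)(x)$ and $(f_j,\sigma_j,c_j)(x-j\tau)$ tends to $0$ uniformly on $I_j$.
\end{lemma}

\begin{proof}
The convergence of $f$ and $\sigma$ is immediate, and it gives (B1). The convergence of $c$ follows because $c'-\sum_jc_j'(\cdot-j\tau)\to0$ in $L^1(\RR)$, by dominated convergence. Conditions (B2) and (B4) are preserved by sums.

For (B3), choose $x_0$ so that $|\sigma_j'|\le\eps\re f_j$ for all $j$ when $|x|\ge x_0$. If $\tau$ is large, then $|f(w)|\le2|f_j(w-j\tau)|$ at points of $Z$ with $|x-j\tau|\le x_0$. So everywhere on $Z$,
\[
 |\sigma_j'(w-j\tau)|\le2\eps\max(1,r(w)^{-1/4})\re f_j(w-j\tau),
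\]
where $r=|f|e^y$. Now sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Sufficient}]
Extend the given arc slightly along its end tangents, and call the result $\Gamma$. Let $K^+$ consist of $K$ and the two endpoints of $\Gamma$. Then \eqref{Lip} and \eqref{Chord} hold on $K^+$, with a larger constant. A {\bf gap} is the closure of a component of $\Gamma\setminus K^+$.

We first modify the gaps, keeping their endpoints and end tangents. A short gap is a graph over its initial tangent line. Replace each sufficiently short gap by the graph of the interpolating cubic. If its endpoints are at distance $d$, the cubic has curvature $O(\lambda(d))$, by \eqref{Lip} and \eqref{Chord}, so its tangent varies by $O(d\lambda(d))$. Replace the finitely many other gaps by $C^1$-close polynomial arcs. The new arc is $C^1$ and close to the old one in position and direction, so it is embedded. We may therefore assume that every gap is real-analytic with curvature $O(\lambda(d))$.

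The compact set $\nu(\Gamma)$ consists of a Lipschitz image of $K^+$ and countably many analytic arcs, so it has area zero. After a rotation, it lies in $\nn(\{|\sigma|\le M-1\})$ for some $M$. Choose $\eps$ so that Proposition~\ref{Disk} applies with $2\eps$. Then choose $\delta$, much smaller than $\eps$, as in Lemma~\ref{Short}.

Now dilate by a large factor $\kappa$. Since $\lambda(d/\kappa)\le\lambda(d)+\lambda(1/\kappa)$ and $\lambda(1/\kappa)/\kappa\to0$, we can arrange the following:
\begin{enumerate}[(i)]
\item $\Gamma$ is $\eps$-straight and $K\subset\Gamma'$. So its tube $U$ satisfies $K^+\cap U=K$.
\item If $p$ precedes $q$ in $K^+$ and $|p-q|\le\delta$, then Lemma~\ref{Short} gives a block whose axis runs from $p$ to $q$, with end tangents $\nu(p)$ and $\nu(q)$.
\item Lemma~\ref{Long} applies to each gap whose endpoints are more than $\delta$ apart.
\end{enumerate}
Fix one block for each pair in (ii) and for each gap in (iii).

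Choose increasing finite sets $K_n\subset K^+$ that contain the endpoints of $\Gamma$, and whose union is dense in $K^+$ and contains the endpoints of all gaps. Given $d_1>0$, if $n$ is large, then any two consecutive points of $K_n$ that are more than $d_1$ apart bound a gap. In particular, for large $n$ each consecutive pair has a block.

Join these blocks by Lemma~\ref{Join}, and write $f^n$ and $c^n$ for the resulting function and axis. Take $\tau=\tau_n$ so large that the differences in that lemma are less than $\min(\delta,1/n)$. Require also that each point of $K\cap K_n$ be within $1/n$ of a point $c^n(x)$ with $f^n(x)<1/n$; the points $x=(j+\frac12)\tau$ serve. Proposition~\ref{Disk} gives a minimal disk $D_n$ properly embedded in $U$. By its first assertion, the curvatures of the $D_n$ blow up at every point of $K$.

Suppose that, along a subsequence, they also blow up at a point $a\in U\setminus K$. By the second assertion, there are $x_n$ with $f^n(x_n)\to0$ and $c^n(x_n)\to a$. Say $x_n\in I_j$, where $j=j(n)$. The axis of the $j$th block comes within $o(1)$ of $a\notin K^+$, so its endpoints are a definite distance apart. For large $n$, it is therefore the block of one of finitely many gaps, and we may assume it is always the same block. Since $a$ is not one of its endpoints, $x_n-j\tau_n$ is bounded. But then $f^n(x_n)\ge f_j(x_n-j\tau_n)$ is bounded away from $0$, a contradiction.
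\end{proof}

\section{Consequences}

\begin{proof}[Proof of Corollary~\ref{Answers}]
Suppose a closed set $K$ satisfies \eqref{Lip} and \eqref{Chord} near a point. Rotate so that $\nu$ is vertical at that point. A compact neighborhood of the point in $K$ then has the form $\{(\phi(t),t):t\in Q\}$, with $Q\subset\RR$ compact. The slope $v(t)$ of $\nu$ is Lipschitz on $Q$, and
\[
 |\phi(t)-\phi(s)-v(s)(t-s)|\le C|t-s|^2\lambda(|t-s|)\qquad(s,t\in Q).
\]
On each bounded component $I$ of $\RR\setminus Q$, let $\phi$ be the cubic with the given values and slopes at the endpoints. On the unbounded components, extend $\phi$ linearly. Then $|\phi''|\le C\lambda(|I|)$ on $I$, and $\phi$ is differentiable with $\phi'=v$ on $Q$.

Since $\lambda$ is decreasing, the inequality in (2) holds when $s$ and $t$ lie in the closure of one component. In general, split $[s,t]$ at its first and last points in $Q$, and use the fact that $t\lambda(t)$ is increasing. With Theorems~\ref{Necessary} and~\ref{Sufficient}, this proves (1) and (2).

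For (3), let $t_j=2^{-j}$ and
\[
 K=\{0\}\cup\{(t_j^2\lambda(t_j),\,t_j):j\ge1\}.
\]
The constant vertical field satisfies \eqref{Lip} and \eqref{Chord}. By the interpolation above and Theorem~\ref{Sufficient}, $K$ is a blow-up set. An embedded $C^1$ curve that contains $K$ near $0$ is locally the graph of a function $\phi$ of $x_3$ with $\phi(0)=\phi'(0)=0$. Since $\phi(t_j)=t_j^2\lambda(t_j)$ for large $j$,
\[
 \sup_{0\le t\le t_j}|\phi'(t)-\phi'(0)|\ge t_j\lambda(t_j).
\]

The first statement in (4) is a special case of Theorem~\ref{Sufficient}. For the second, the set $\{0\}\cup\{(t_j^{3/2},t_j):j\ge1\}$ lies in a $C^1$ arc, but it violates \eqref{Chord} at $p=0$ for every choice of $\nu(0)$.
\end{proof}

\begin{remark}
White's $C^1$ theorem also holds in Riemannian $3$-manifolds \cite[Remark 7]{W}. Corollary~\ref{Answers}(3) shows that no modulus better than $t\lambda(t)$ can hold in that generality. Our proofs use the Weierstrass representation, however, and we claim Theorems~\ref{Necessary} and~\ref{Sufficient} only for the Euclidean metric.
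\end{remark}

\begin{thebibliography}{99}

\bibitem{BB} J. Bernstein and C. Breiner, \emph{Helicoid-like minimal disks and uniqueness}, J. Reine Angew. Math. \textbf{655} (2011), 129--146.

\bibitem{CM1} T. H. Colding and W. P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold I}, Ann. of Math. \textbf{160} (2004), 27--68.

\bibitem{CM2} \bysame, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold II}, Ann. of Math. \textbf{160} (2004), 69--92.

\bibitem{CM4} \bysame, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold IV}, Ann. of Math. \textbf{160} (2004), 573--615.

\bibitem{CMex} \bysame, \emph{Embedded minimal disks: proper versus nonproper---global versus local}, Trans. Amer. Math. Soc. \textbf{356} (2004), 283--289.

\bibitem{CMexc} \bysame, \emph{An excursion into geometric analysis}, Surveys in Differential Geometry IX (2004); arXiv:math/0309021.

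\bibitem{CY} \bysame, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. \textbf{167} (2008), 211--243.

\bibitem{D} B. Dean, \emph{Embedded minimal disks with prescribed curvature blowup}, Proc. Amer. Math. Soc. \textbf{134} (2006), 1197--1204.

\bibitem{HW1} D. Hoffman and B. White, \emph{Sequences of embedded minimal disks whose curvatures blow up on a prescribed subset of a line}, Comm. Anal. Geom. \textbf{19} (2011), 487--502.

\bibitem{HW2} \bysame, \emph{Limiting behavior of sequences of properly embedded minimal disks}, arXiv:1706.06186.

\bibitem{Kh} S. Khan, \emph{A minimal lamination of the unit ball with singularities along a line segment}, arXiv:0902.3641.

\bibitem{K1} S. J. Kleene, \emph{A minimal lamination with Cantor set-like singularities}, arXiv:0910.0199.

\bibitem{K2} \bysame, \emph{Minimal laminations with prescribed convex curvature blowup}, arXiv:1410.3183.

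\bibitem{M1} W. H. Meeks III, \emph{Regularity of the singular set in the Colding--Minicozzi lamination theorem}, Duke Math. J. \textbf{123} (2004), 329--334.

\bibitem{M2} \bysame, \emph{The limit lamination metric for the Colding--Minicozzi minimal lamination}, Illinois J. Math. \textbf{49} (2005), 645--658.

\bibitem{MR} W. H. Meeks III and H. Rosenberg, \emph{The uniqueness of the helicoid}, Ann. of Math. \textbf{161} (2005), 727--758.

\bibitem{MW} W. H. Meeks III and M. Weber, \emph{Bending the helicoid}, Math. Ann. \textbf{339} (2007), 783--798.

\bibitem{O} R. Osserman, \emph{On the Gauss curvature of minimal surfaces}, Trans. Amer. Math. Soc. \textbf{96} (1960), 115--128.

\bibitem{W} B. White, \emph{Curvatures of embedded minimal disks blow up on subsets of $C^1$ curves}, J. Differential Geom. \textbf{100} (2015); arXiv:1103.5551.

\end{thebibliography}

\end{document}
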